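\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Graph metrics and nonnegative curvature: the additive error is bounded in terms of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an $n$-dimensional complete Riemannian manifold of nonnegative sectional curvature, or more generally an Alexandrov space of nonnegative curvature. We consider the problem of Burago and Ivanov of approximating $X$ by a graph of bounded degree up to an additive error. We prove that $X$ lies within Gromov--Hausdorff distance $C_n$ of an unweighted graph of maximum degree three, where $C_n$ depends on $n$ alone.
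\end{abstract}

\section{Introduction}

This paper asks how accurately the metric of a curved space can be reproduced by counting edges in a sparse graph. Write $|yz|$ for the distance in a metric space $X$, and $d_H$ for the distance in a connected graph $H$ with edges of length one. We say that $H$ \emph{approximates $X$ with error $C$} if there is a map $x:V(H)\to X$ whose image is $C$-dense and which satisfies
\[
\big|d_H(u,v)-|x(u)x(v)|\big|\le C\qquad\text{for all }u,v\in V(H).
\]

\begin{theorem}\label{thm:main}
For every $n$ there is a constant $C_n$ such that every complete Alexandrov space of nonnegative curvature and dimension at most $n$ is approximated with error $C_n$ by a graph of maximum degree at most three.
\end{theorem}

\begin{remark}
There is no assumption on symmetry, smoothness, diameter, volume or injectivity radius. The one constant $C_n$ serves all complete $n$-manifolds of nonnegative sectional curvature, all their dilates and all their Gromov--Hausdorff limits. For instance, $C_2$ serves all convex surfaces in $\R^3$.
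\end{remark}

Burago and Ivanov \cite{BI} asked which complete manifolds are at finite Gromov--Hausdorff distance from a \emph{uniform graph}, meaning a graph of bounded degree whose edge lengths lie between two positive constants. They also asked on which features of a class of manifolds the constants depend. Theorem~\ref{thm:main} answers both questions for nonnegative curvature, using unit lengths only.

\subsection{Background and related work}
It is proved in \cite{BI} that the Euclidean plane and all Gromov hyperbolic geodesic spaces of bounded geometry are approximable by uniform graphs. That paper singles out $\R^3$ and the family of large round spheres as cases it cannot decide. Its construction for the plane uses real edge lengths.

The question for unit lengths in the plane is attributed to Benjamini, Erd\H os, Kleiner, Kozma, Pach and Schramm; see \cite{PPS,Be13,PT}. Pach, Pollack and Spencer \cite{PPS} achieved multiplicative error $1+\varepsilon$, and Radin and Sadun \cite{RS} achieved $1+o(1)$ with the pinwheel tiling. Cai et al.\ \cite{CCD} obtained additive error $O(d^{8/9})$ at distance $d$ on a weighted grid, using a hierarchy of highways. Pach and Tardos \cite{PT} adapted this to unweighted graphs, with error $o(d^{5/6})$, and list bounded error as open. Benjamini \cite{Be26} obtained bounded error for the distances from two fixed points. The Euclidean and spherical questions concern the most symmetric spaces covered by Theorem~\ref{thm:main}. Our subject is the whole class.

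Our starting network is a hierarchy of highways in the spirit of \cite{CCD,PT}. The parabolic scaling we use appears in the work of Aldous and Kendall \cite{AK} on networks with small excess route length. Overlapping thin tubes a little at each of many scales is the principle of the Besicovitch--Perron construction \cite{Per}. Joining several graphs by edges of a large fixed length is taken from \cite{BI}.

\subsection{New challenges beyond the plane}
The graph in \cite{BI} is invariant under horizontal translations, which reduces the problem to a question about equidistributed sequences. Nothing of this kind is available in a general space, and we use only comparison inequalities.

Collapse causes two further difficulties. First, the apparent dimension of $X$ may change with the location and the scale. We therefore count with packing numbers, and use the fact that they can only grow as the scale decreases. Second, parts of $X$ may look one-dimensional. There our main mechanism, which needs transversal geodesics, is unavailable. Section~\ref{sec:width} shows that boundedly many geodesics serve all such parts.

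Finally, edge lengths must be integers, and we cannot afford a rounding error at every junction. So all paths carry a phase in $\R/\Z$, and we join paths only where their phases agree.

\subsection{A heuristic outline of the proof}
This subsection is informal and is not used later. A geodesic of length $\ell$ can be moved sideways by $\sqrt{\ell h}$ at a cost $O(h)$ in length. Group geodesics into cells according to position, direction and phase, at this precision. One highway per cell, for every dyadic $\ell$ and with $h=\ell^{-\beta}$, gives routes with bounded total error. But each scale contributes at least a constant density of vertices, so the resulting graph is far too dense.

We reduce the density by letting highways share edges. Suppose that several highways cross near one point at a small angle $\alpha$. We may identify them along a length $s$ if $s\alpha^2$ is small compared with $h$. This creates shortcuts. However, a path that changes highways there has to turn, and over a length $Qs$ with $Q$ large the turn costs more than the shortcut saves. So the errors do not accumulate along a path.

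A single angular scale lets us merge only a fraction $1/Q$ of each highway. Many scales let us merge nearly all of it, each point at most once. The outcome is a renormalization step which divides $\ell$ by a constant, multiplies $h$ by a constant, and divides the number of highways per cell by four. We run it from the diameter of $X$ down to a constant scale.

\subsection{Notation conventions}
Geodesics are shortest paths of unit speed, and $B(z,\rho)$ is a closed ball. A \emph{$\rho$-net} is a maximal $\rho$-separated subset of $X$. A \emph{foot} of $y$ on a geodesic $\sigma$ is a time $t$ minimizing $|y\sigma(t)|$. Constants $c$ and those in $O(\cdot)$, $\Omega(\cdot)$ and $\asymp$ depend only on $n$, unless we say otherwise. In a lemma whose hypotheses contain such symbols, the constants in the conclusion also depend on those in the hypotheses. Until the last paragraph of the paper, $X$ is compact and has more than one point.

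\section{Preliminaries}

\subsection{Comparison geometry}
We use the following standard facts; see \cite{BGP} and \cite[Chapters 4 and 10]{BBI}.
\begin{enumerate}[(F1)]
\item For a point $y$ and a geodesic $\sigma$, the function $|y\sigma(t)|^2-t^2$ is concave.
\item To \emph{contract towards $z$ by $\lambda\le1$} is to replace each $y$ by the point at fraction $\lambda$ of some geodesic from $z$ to $y$. This multiplies distances from $z$ by $\lambda$, and other distances by at least $\lambda$.
\item The three Euclidean comparison angles at $z$ determined by three other points have sum at most $2\pi$.
\item For $K\ge1$, a ball of radius $Kr$ contains $O(K^n)$ points of any $r$-separated set.
\item If a geodesic $\sigma$ from $p$ makes angle $\psi$ with a geodesic of length $s$ from $p$ to $y$, then $|y\sigma(u)|^2\le s^2+u^2-2su\cos\psi$. If $p$ is a farthest point from $q$, then every geodesic from $p$ makes an angle at most $\pi/2$ with some geodesic from $p$ to $q$.
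\end{enumerate}

\begin{lemma}\label{lem:ext}
Let $|az|=s>0$, $|zy|=t$ and $|zy'|=t'$. If $|ay|\ge s+t-\varepsilon$ and $|ay'|\ge s+t'-\varepsilon$, then
$|yy'|^2\le(t-t')^2+4\varepsilon(t+t'+2tt'/s)$.
\end{lemma}
\begin{proof}
Let $\pi-\psi$ be the comparison angle at $z$ between $a$ and $y$. Then $4st\sin^2(\psi/2)=(s+t)^2-|ay|^2\le2(s+t)\varepsilon$. The same holds for $y'$, with an angle $\psi'$. By (F3), the comparison angle between $y$ and $y'$ is at most $\psi+\psi'$. Hence $|yy'|^2\le(t-t')^2+8tt'(\sin^2(\psi/2)+\sin^2(\psi'/2))$.
\end{proof}

\subsection{Points and paths near a geodesic}
Let $h/\ell$ be sufficiently small and put $w=\sqrt{\ell h}$. In the rest of this section $\sigma$ is a geodesic. The times at which it is considered are within $O(\ell)$ of each other and at distance $\Omega(\ell)$ from its ends. We write
\[
y\approx\sigma(t)\quad\text{if }|y\sigma(t)|=O(w)\text{ and $y$ has a foot }t+O(h),
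\]
and call this closeness \emph{at scale $\ell$}. A map $f$ from an interval to $X$ \emph{follows} $\sigma$ if $f(t)\approx\sigma(t)$ throughout. It is \emph{straight} if $|f(t)f(t')|=|t-t'|+O(h)$ throughout.

\begin{lemma}\label{lem:tube}
\begin{enumerate}[(a)]
\item If $y$ has an interior foot $t$ on any geodesic $\gamma$, then $|y\gamma(t+u)|^2\le|y\gamma(t)|^2+u^2$.
\item If $y\approx\sigma(t)$ and $y'\approx\sigma(t')$, then $|yy'|\ge|t-t'|-O(h)$. If also $|t-t'|\asymp\ell$, then $|yy'|=|t-t'|+O(h)$.
\item If $y'\approx\sigma(t')$, $|y\sigma(t)|=O(w)$, $|t-t'|\asymp\ell$ and $|yy'|=|t-t'|+O(h)$, then $y\approx\sigma(t)$.
\item If $t_0\le t\le t_1$, and $y_i\approx\sigma(t_i)$ and $|yy_i|\le|t-t_i|+O(h)$ for $i=0,1$, then $y\approx\sigma(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The concave function $|y\gamma(t+u)|^2-u^2$ is at least $|y\gamma(t)|^2-u^2$, with equality at $0$. So it is maximal at $0$.

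(b) We may assume that $t\le t'$ are the feet. For the upper bound, pass through $\sigma((t+t')/2)$ and use (a). For the lower bound, take $b\asymp\ell$, go from $\sigma(t-b)$ to $\sigma(t'+b)$ through $y$ and $y'$, and use (a).

(c) Apply (b) with the foot of $y$ in place of $t$.

(d) Take $b\asymp\ell$, $z=\sigma(t_0-b)$ and $a=\sigma(t_0-2b)$. By (b), $|zy|\le t-t_0+b+O(h)$ and $|ay|\ge|ay_1|-|y_1y|\ge t-t_0+2b-O(h)$. Lemma~\ref{lem:ext} gives $|y\sigma(t)|=O(w)$, and (c) applies with $y'=z$.
\end{proof}

By (b) and (d), following is a symmetric relation between geodesics. It is also transitive, in the following form: if $\sigma'$ follows $\sigma$, and $y\approx\sigma'(t)$ at a scale $\lambda\le\ell$ with the same $h$, then $y\approx\sigma(t)$ at scale $\ell$.

\begin{lemma}\label{lem:stab}
Let $|t_1-t_0|\asymp\ell$.
\begin{enumerate}[(a)]
\item If $f$ is straight, $f(t_0)\approx\sigma(t_0)$ and $|f(t_1)\sigma(t_1)|=O(w)$, then $f$ follows $\sigma$.
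\item If a geodesic $\gamma$ satisfies $|\gamma(t_i)\sigma(t_i)|\le\rho\le c\ell$ for $i=0,1$, then $|\gamma(t)\sigma(t)|=O(\rho)$ for all $t$.
\item If $f$ is straight on $[t_0-\ell,t_1+\ell]$, then on $[t_0+\ell,t_1-\ell]$ it follows any geodesic that leaves $f(t_0)$ at time $t_0$ and ends at $f(t_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Lemma~\ref{lem:tube}(c) gives $f(t_1)\approx\sigma(t_1)$, so we may assume $t_0<t_1$. Times in between are covered by Lemma~\ref{lem:tube}(d). For $t>t_1$, put $z=\sigma((t_0+t_1)/2)$. Passing through $f(t_1)$ shows that $|zf(t)|\le t-(t_0+t_1)/2+O(h)$. Lemma~\ref{lem:ext} with $a=f(t_0)$ now gives $|f(t)\sigma(t)|=O(w)$, and Lemma~\ref{lem:tube}(c) applies. The case $t<t_0$ is symmetric.

(b) Shift the parameter of $\gamma$ by $O(\rho)$ and use (a) with $h=\rho^2/\ell$.

(c) Lemma~\ref{lem:ext} with $a=f(t_0-\ell)$ and $z=f(t_0)$ gives the distance bound. The distances from $f(t)$ to the two ends locate its foot up to $O(h)$, by Lemma~\ref{lem:tube}(a).
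\end{proof}

\begin{lemma}\label{lem:angle}
Let $\gamma,\gamma'$ be geodesics on $[-2a,2a]$, and let $\delta=|\gamma(0)\gamma'(0)|$ and $D=|\gamma(a)\gamma'(a)|$ be at most $ca$. Then for $0<u\le a$,
\[
uD/a-O(\delta)\le|\gamma(u)\gamma'(u)|\le O(\delta+uD/a).
\]
\end{lemma}
\begin{proof}
Let $y$ be at fraction $u/a$ of a geodesic from $\gamma(0)$ to $\gamma'(a)$, whose length is $b=a+O(D)$. Then $|y\gamma'(u)|=O(\delta)$ by Lemma~\ref{lem:stab}(b), and $|y\gamma(u)|\ge uD/a$ by (F2). Lemma~\ref{lem:tube}(b) gives $|\gamma(-a)\gamma'(a)|\ge a+b-O(D^2/a)$. Contracting towards $\gamma(0)$, we get $|\gamma(-u)y|\ge u+ub/a-O(uD^2/a^2)$. Lemma~\ref{lem:ext} then yields $|y\gamma(u)|=O(uD/a)$.
\end{proof}

\subsection{Packing numbers and random geodesics}
For $\rho\ge r$, let $P_r(z,\rho)$ be the largest size of an $r$-separated subset of $B(z,\rho)$. Put
\[
\theta_r(z,\rho)=(r/\rho)P_r(z,\rho),
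\]
which measures a cross-section of the ball. By (F2),
\begin{equation}\label{eq:mono}
\theta_{Kr}(z,K\rho)\le\theta_r(z,\rho)\qquad(K\ge1).
\end{equation}
Together with (F4), this shows that $P_r(z,\rho)$ changes by a bounded factor when $r$ or $\rho$ does, or when $z$ moves by $O(\rho)$. Also, any $r$-net has $\asymp P_r(z,\rho)$ points in $B(z,\rho)$.

\begin{lemma}\label{lem:pack}
\begin{enumerate}[(a)]
\item If $\rho\le c\ell$, then $P_r(\sigma(t),\rho)\asymp P_r(\sigma(t'),\rho)$.
\item Let $r\le\delta\le\rho\le\zeta/10$. An $r$-separated set of points $y\in B(z,\rho)$ with $||ay|-\zeta|\le\delta$ has size $O((\delta/\rho)P_r(z,\rho))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Contract towards a point of $\sigma$ at distance $\asymp\ell$ beyond $\sigma(t')$, so that $\sigma(t)$ goes to $\sigma(t')$. The ratio is $\Omega(1)$. By Lemma~\ref{lem:stab}(b), the image of $B(\sigma(t),\rho)$ lies within $O(\rho)$ of $\sigma(t')$.

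(b) Contract the set towards $a$ by each ratio $1-4j\delta/\zeta$ with $0\le j\le\rho/\delta$. The images are disjoint, and their union is an $r/2$-separated subset of $B(z,6\rho)$.
\end{proof}

\begin{lemma}\label{lem:hit}
Let $\N$ be an $r$-net, $r\le\rho\le c\ell$ and $t_1-t_0\asymp\ell$. Let $y_0,y_1$ be independent, with $y_i$ uniform among the points of $\N$ in a ball of radius $\asymp\rho$ centered within $O(\rho)$ of $\sigma(t_i)$. For $r\le\delta=O(\rho)$, a geodesic from $y_0$ to $y_1$ meets $B(z,\delta)$ with probability $O(\theta_r(z,\delta)/\theta_r(z,\rho))$.
\end{lemma}
\begin{proof}
The geodesic stays within $O(\rho)$ of $\sigma$, so we may assume that $z$ does too. Both balls then contain $\asymp P_r(z,\rho)$ points of $\N$. Let $y_s$ be the point at fraction $s$ of the geodesic. If $s\le1/2$ and $y_1$ is fixed, then different values of $y_0$ give $r/2$-separated values of $y_s$, by (F2). Hence $y_s\in B(z,2\delta)$ with probability $O(P_r(z,\delta)/P_r(z,\rho))$. The case $s\ge1/2$ is symmetric. This probability vanishes outside an interval of $s$ of length $O(\rho/\ell)$. If the geodesic meets $B(z,\delta)$, then $y_s\in B(z,2\delta)$ for a set of $s$ of measure $\Omega(\delta/\ell)$. Integrate over $s$.
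\end{proof}

\subsection{A simultaneous concentration bound}
\begin{lemma}\label{lem:lll}
Consider finitely many functions $Z$ of independent random variables. Suppose that each function depends on at most $KM$ variables and changes by at most $K$ when one of them changes. Suppose also that each variable enters at most $K\ell M$ functions. If $M\ge(\log\ell)^4$ and $\ell$ is large in terms of $K$, then with positive probability $Z\le\E Z+M^{2/3}$ for all $Z$.
\end{lemma}
\begin{proof}
By McDiarmid's inequality \cite{McD}, each bound fails with probability at most $\exp(-2M^{1/3}/K^3)$. Each function shares variables with at most $K^2\ell M^2$ others. The Lov\'asz local lemma \cite{AS} applies.
\end{proof}

\section{The width of an Alexandrov space}\label{sec:width}
We measure how far $X$ is from being one-dimensional near $y$ by the \emph{width}
\[
W(y)=\sup_{y_1,y_2,y_3\in X}\Big\{\min_{i\ne j}\big(|y_iy_j|-\big||yy_i|-|yy_j|\big|\big)-\tfrac1{100}\max_i|yy_i|\Big\}.
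\]
This function is nonnegative and $3$-Lipschitz.

\begin{lemma}\label{lem:W}
\begin{enumerate}[(a)]
\item If $W(y)>2\rho$ and a geodesic $\gamma$ passes through $y$, then $B(y,\rho)$ contains a point at distance at least $\rho/400$ from $\gamma$.
\item If all points of a geodesic of length $\delta/5$ are at distance between $\delta$ and $1.03\delta$ from $y$, then $W(y)\ge\delta/20$. In particular this holds if $y$ is at distance $\delta$ from a geodesic of length at least $\delta$ and has an interior foot on it.
\item If a geodesic $\gamma$ is defined on $[t-10a,t+10a]$ and $|t'-t|\le a$, then $W(\gamma(t'))=\Omega(W(\gamma(t)))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take a triple of value more than $2\rho$, so that $\max_i|yy_i|>\rho$. Contract it towards $y$ until this maximum equals $\rho$. The minimum in the definition is then at least $\rho/100$. If all three points are within $\delta$ of $\gamma$, two of them have feet on the same side of $y$, and the minimum is at most $4\delta$.

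(b) Use the two ends and the midpoint. The second assertion follows from Lemma~\ref{lem:tube}(a).

(c) Put $W=W(\gamma(t))$. By the Lipschitz property and symmetry we may assume $t'-t>W/6$. Let $\rho=cW$ with $c$ small, and take $y$ from (a) at $\gamma(t)$. Let $\omega$ be a geodesic from $y$ to $z=\gamma(2t'-t)$. By Lemma~\ref{lem:stab}(b), its midpoint is within $O(\rho)$ of $\gamma(t')$. So a point $y'$ of $\omega$ nearest to $\gamma(t')$ lies in the middle third. The contraction towards $z$ that takes $y$ to $y'$ takes some point of $\gamma$ to $\gamma(t')$. Thus $|y'\gamma(t')|\ge\rho/1200$, and (b) applies.
\end{proof}

\begin{lemma}\label{lem:axes}
There are $O(1)$ geodesics, called \emph{axes}, such that every $y\in X$ is within $20W(y)$ of one of them.
\end{lemma}
\begin{proof}
Let $|pq|=\operatorname{diam}X$. Among the geodesics from $p$ to $q$, choose a maximal family whose angles at $p$ are pairwise at least $0.01$. Choose a second such family for the angles at $q$. Both have size $O(1)$, by (F4) applied in small balls.

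Suppose that $0<s=|yp|\le|yq|$. By (F5), some axis $\gamma$ makes an angle at most $\pi/2+0.01$ with a geodesic from $p$ to $y$. If $y$ has an interior foot on $\gamma$, use Lemma~\ref{lem:W}(b). Otherwise $p$ is a nearest point, and $s^2\le|y\gamma(u)|^2\le s^2+u^2+0.02su$. So Lemma~\ref{lem:W}(b) applies to $\gamma[0,s/5]$.
\end{proof}

Call a geodesic $\gamma:[0,T]\to X$ \emph{thick} if $1+W(\gamma(t))\ge c_0\sqrt{\min(t,T-t)}$ for all $t$. Here $c_0>0$ is a small constant depending on $n$, fixed by the next proof.

\begin{proposition}\label{prop:reduce}
Any two points $y,y'$ are joined by a concatenation of $O(1)$ thick geodesics and segments of axes, of total length $|yy'|+O(1)$.
\end{proposition}
\begin{proof}
Let $\gamma:[0,T]\to X$ join them, and put $\lambda(t)=(1+W(\gamma(t)))^2$. Call an integer $t$ \emph{narrow} if $\lambda(t)\le10^{-4}\min(t,T-t)$. For narrow $t$, fix an axis and a point $a(t)$ on it within $20\sqrt{\lambda(t)}$ of $\gamma(t)$.

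Write $\lambda=\lambda(t)$. By (F1), geodesics from $a(t)$ to $\gamma(t-\lambda)$ and to $\gamma(t+\lambda)$ have total length at most $2\lambda+400$. Both are thick. Indeed, a point $z$ on either has a foot $t'$ on $\gamma$ with $|t'-t|\le44\lambda$. If $\delta=|z\gamma(t')|$, then Lemma~\ref{lem:W} gives
\[
W(z)\ge\max\big(\delta/20,\;W(\gamma(t'))-3\delta\big)=\Omega(W(\gamma(t'))) =\Omega(W(\gamma(t))).
\]

Suppose that we have reached $\gamma(u)$, starting with $u=0$. Let $t$ be the least narrow integer with $t-\lambda(t)\ge u$. Each integer $s\in[u,t-\lambda(t)]$ is either not narrow or has $\lambda(s)>s-u$. Since $W$ is Lipschitz, $\gamma[u,t-\lambda(t)]$ is thick. If there is no such $t$, then $\gamma[u,T]$ is thick for the same reason, and we finish along it.

Otherwise, let $t'$ be the largest narrow integer that has the same axis as $t$ and satisfies $t'-\lambda(t')\ge t+\lambda(t)$. Put $t'=t$ if there is none. Travel through
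\[
\gamma(u),\quad\gamma(t-\lambda(t)),\quad a(t),\quad a(t'),\quad\gamma(t'+\lambda(t')).
\]
This is longer than the corresponding part of $\gamma$ by at most $800$. Repeat with $u=t'+\lambda(t')$. By the choice of $t'$, no axis is used twice.
\end{proof}

The width will enter the induction through the following estimate.

\begin{lemma}\label{lem:porous}
There is $\kappa=\kappa(n)>0$ with the following property. Let $\sigma$ be a geodesic on $[-\ell,\ell]$, let $R\ge1$ and $Rr\le D\le c\ell$, and suppose that $W>2D$ on $\sigma[-D,D]$. Then $\theta_r(\sigma(0),D/R)=O(R^{-\kappa}\theta_r(\sigma(0),D))$.
\end{lemma}
\begin{proof}
Let $T(\rho)$ be the number of points of an $r$-net within $\rho$ of $\sigma[-D,D]$. By Lemma~\ref{lem:pack}(a), $T(\rho)\asymp(D/r)\theta_r(\sigma(0),\rho)$ for $r\le\rho\le2D$. For $1000r\le\rho\le D$, apply Lemma~\ref{lem:W}(a) at points spaced $4\rho$ apart. This gives $\Omega(D/\rho)$ disjoint balls of radius $\rho/800$ whose points are counted by $T(2\rho)$ but not by $T(\rho/1000)$. Hence $T(\rho/1000)\le(1-c)T(2\rho)$. Iterate this inequality.
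\end{proof}

\section{Multi-scale analysis on networks}
Subsection~\ref{sub:hyp} states the induction hypotheses and the renormalization step, which is proved in Subsections~\ref{sub:con}--\ref{sub:count}. Subsection~\ref{sub:init} builds the network to which the step is applied.

\subsection{The induction hypotheses}\label{sub:hyp}
A \emph{network} is a finite directed graph whose edges are intervals of positive length, together with three further data:
\begin{itemize}
\item a continuous \emph{phase} in $\R/\Z$, increasing at unit speed along every edge;
\item a \emph{position} $x(\xi)\in X$ for every point $\xi$, not necessarily continuous in $\xi$;
\item a set of \emph{active} edges, the others being \emph{passive}.
\end{itemize}
We call the vertices \emph{nodes} and the points of phase zero \emph{ticks}. A point is active if it lies on an active edge. Let $U$ be the union of the edges incident to active nodes. Paths respect the orientation and may start or end inside edges. They are parametrized by a \emph{time} congruent to the phase. The \emph{gain} of a path is the distance between the positions of its ends, minus its length.

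Given constants $\Lambda\ge A\ge4$, put
\[
\beta=\log A/\log\Lambda,\qquad h=h(\ell)=\ell^{-\beta},\qquad w=w(\ell)=\sqrt{\ell h}.
\]
Thus $h(\ell/\Lambda)=Ah(\ell)$. Fix a $w$-net for each $\ell$. The \emph{$\ell$-key} of a pair $(y^-,y)$ is $(p,z,\lfloor|py|/h\rfloor)$, where $p$ and $z$ are the net points nearest to $y^-$ and $y$. Ties are broken by a fixed order. A map $f$ has at time $t$ the key of $(f(t-\ell),f(t))$. A tick \emph{has} a key if the positions along some path through it have that key there.

Lemmas~\ref{lem:tube} and \ref{lem:stab}(a) give two properties of keys.
\begin{enumerate}[(K1)]
\item The maps that follow a given $\sigma$ have only $O(1)$ different keys at a given time.
\item If $f$ follows $\sigma$, and a straight map $f'$ has at time $t'$ the key that $f$ has at time $t$, then $f'(t'+u)\approx\sigma(t+u)$.
\end{enumerate}
For (K1), there are $O(1)$ choices of $p$ and $z$, and the foot of $p$ determines $|pf(t)|$ up to $O(h)$. For (K2), the equality $|pf'(t')|=|pf(t)|+O(h)$ gives $f'(t')\approx\sigma(t)$.

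The hypotheses with parameters $(\ell,M)$ are as follows, where $\Delta$ is a further constant.
\begin{enumerate}[(H1)]
\item Every path has gain at most $h$.
\item Edges in $U$ have length at least $100\ell$. Every active node has in-degree and out-degree between $1$ and $\Delta$.
\item Every path in $U$ of length at most $100\ell$ has gain at least $-h$.
\item $W(x(\xi))\ge\Lambda w$ for all $\xi\in U$.
\item At most $M$ active ticks have any given $\ell$-key.
\end{enumerate}

\begin{proposition}\label{prop:step}
There are $A$ and $\Lambda$, depending only on $n$, such that the following holds for every large enough $\Delta$, all $\ell\ge\ell_*(n,\Delta)$ and all $M\ge(\log\ell)^4$. If a network satisfies (H1)--(H5) with parameters $(\ell,M)$, then some outcome of the construction in Subsection~\ref{sub:con} satisfies them with parameters $(\ell/\Lambda,M/4)$.
\end{proposition}

\subsection{Induction step: construction of the new network}\label{sub:con}
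We choose $A$ first. Then we choose a small $\eta$ with $\eta^{-1/2}\in\Z$, a large $R$, a large integer $Q$ and a large $\Lambda$, in this order. Implicit constants do not depend on $\eta,R,Q,\Lambda$. The letter $K$ denotes constants that may depend on all these parameters and on $\Delta$. Put
\[
N=Q/\sqrt\eta,\quad \epsilon=\frac1{8N},\quad \ell'=\ell/\Lambda,\quad h'=Ah,\quad\mu=\sqrt\Lambda,\quad r=w/\mu=\sqrt{h\ell'},
\]
and for $1\le i\le N$,
\[
s_i=(\eta/Q)^i\ell,\qquad b_i=Qs_i/4,\qquad\rho_i=\sqrt{\eta hs_i},\qquad D_i=\eta\ell\rho_i/s_i.
\]
We require $\ell'\le\epsilon\eta s_N/1000$. Then
\begin{equation}\label{eq:sizes}
r\le\rho_i\le w,\qquad\eta\sqrt Q\,w\le D_i\le\mu w.
\end{equation}
As $\ell$ is large, $\mu w$ is much smaller than $\ell'$. Fix an $r$-net $\N$, a $D_i$-net $\mathcal Q_i$ for each $i$, and an $\ell/100$-net of \emph{anchors}. Fix also one geodesic for each ordered pair of points.

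\medskip\noindent\emph{Links and frames.}
Cut the active edges into \emph{links} of length between $\ell$ and $2\ell$. At each active node, also declare the adjacent part of length $2\ell$ of each passive edge to be a link. Let a link $e$ from $u$ to $v$ occupy the times $[t_u,t_v]$.

By (H1)--(H3), $e$ extends by $40\ell$ in both directions to a path with straight positions. Lemma~\ref{lem:stab} provides a geodesic $\sigma_e$, the \emph{frame} of $e$. For times within $30\ell$ of $[t_u,t_v]$, the positions along every such extension follow $\sigma_e$. In particular, frames of consecutive links follow each other.

For an active link, choose an anchor $a_e$ within $\ell/100$ of $\sigma_e(t_u-5\ell)$. By (F1), the distance $F$ from $a_e$ along a geodesic satisfies
\begin{equation}\label{eq:slope}
F(t+s)\le F(t)+sF'(t)+s^2/(2F(t)).
\end{equation}
Taking $s=\ell$ shows that $F'\ge3/4$ along $\sigma_e$ on $[t_u-\ell,t_u+8\ell]$. The \emph{label} $q_e$ is the point of this segment at distance $10\ell$ from $a_e$.

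\medskip\noindent\emph{Stage 1: random geodesics.}
All random choices below are independent. For each active endpoint $v$ of a link, take the frame $\sigma_v$ of one incident link, with time shifted to be $0$ at $v$. Choose $\chi_v$ uniformly in $[0,\ell/4]$, and then $y_v$ uniformly in $\N\cap B(\sigma_v(\chi_v),w)$. Let $g_v=\chi_v+O(w)$ be a foot of $y_v$ on $\sigma_v$.

\emph{Slide} $v$ by $g_v$: lengthen all incoming links by $g_v$, shorten all outgoing links by $g_v$, and add $g_v$ to the phase of $v$. Paths through $v$ keep their lengths. At passive endpoints put $g_v=0$ and $y_v=x(v)$.

The link $e$ now occupies the times $[t_u+g_u,t_v+g_v]$. Choose $j_e$ uniformly in $[0,h]$, and let $\Gamma_e$ be the geodesic from $y_u$ to $y_v$ that starts at time $t_u+g_u+j_e$. By Lemma~\ref{lem:tube}, it ends at time $t_v+g_v+O(h)$ and follows $\sigma_e$. Define a position map $x^0$ on $e$ by $\Gamma_e$, using the nearest endpoint at times outside its domain. Set $x^0(v)=y_v$, and $x^0=x$ off the links.

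\medskip\noindent\emph{Stage 1, continued: windows.}
For each active link $e$ and each \emph{round} $i\le N$, choose $\alpha_{e,i}$ uniformly in $\{1,\dots,Q/\eta\}$. Consider the spheres about $a_e$ with radii $\zeta\in\eta s_i\alpha_{e,i}+Qs_i\Z$. By \eqref{eq:slope} with $s=\eta\ell$, we have $F'\ge1/2$ along $\Gamma_e$ at distance at least $\eta\ell$ from its ends.

Suppose that $\Gamma_e$ crosses one of these spheres at distance at least $2\eta\ell$ from its ends. Let $o\in\N$ be nearest to the crossing point. Let $m$ be a foot of $o$ on $\Gamma_e$, rounded down to a multiple of $\lceil1/(\epsilon h)\rceil^{-1}$. We call $[m-s_i,m+s_i]$ a \emph{window} with \emph{center} $m$, and $[m-b_i,m+b_i]$ its \emph{zone}. Zones of one round on one link are disjoint. By Lemma~\ref{lem:tube}(a) and the choice of $\Lambda$,
\begin{equation}\label{eq:center}
|o\,\Gamma_e(m+u)|\le|u|+2\epsilon h\qquad(s_i/2\le|u|\le b_i).
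\end{equation}
The \emph{type} of the window is
\[
(i,\ a_e,\ \zeta,\ o,\ q,\ m\bmod1),
\]
where $q\in\mathcal Q_i$ is nearest to $q_e$. Going through the rounds in order, \emph{keep} a window if its zone misses all windows kept on that link in earlier rounds.

Divide the kept windows of each type into \emph{teams}, by greedy coloring, so that labels within a team are more than $D_i/R$ apart. A team has $O(R^n)$ members. The number of teams of a type is at most the largest number of windows of that type with labels within $D_i/R$ of the label of one of them.

\begin{lemma}\label{lem:two}
Consider two windows of round $i$ with the same anchor and the same $q$. Let $\Gamma,\Gamma'$ be their geodesics and $m,m'$ their centers.
\begin{enumerate}[(a)]
\item If $|\Gamma(t)\Gamma'(t')|=O(\rho_i)$, where $|t-m|,|t'-m'|\le2s_i$, then $|\Gamma(t+u)\Gamma'(t'+u)|=O(\rho_i)$ for $|u|\le5s_i$.
\item If they also have the same $o$, then a point within $O(\rho_i)$ of $\Gamma[m-3s_i,m+3s_i]$ has feet $m+u$ on $\Gamma$ and $m'+u+O(h)$ on $\Gamma'$.
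\item Let $C$ depend only on $n$, and let $Q$ be large enough. If the windows are distinct members of one team, then $|\Gamma(m-b_i)\Gamma'(m'+b_i)|\le2b_i-Ch$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $a=\eta\ell/2$.

(a) The frames are $O(w)$ apart at $t,t'$, and their labels are $O(D_i)$ apart. By Lemma~\ref{lem:stab}(b), $|\Gamma(t\pm a)\Gamma'(t'\pm a)|=O(D_i)$. Apply Lemma~\ref{lem:angle} in both directions.

(b) Call the point $z$, and put $p=\Gamma(m+5s_i)$. By (a), the points $o,z,p$ are within $O(\rho_i)$ of both geodesics. By Lemma~\ref{lem:tube}(b) at scale $s_i$, on either geodesic the foot of $z$ exceeds the center by $|op|-|zp|+O(h)$.

(c) Let $D=|\Gamma(m+a)\Gamma'(m'+a)|$. By Lemma~\ref{lem:stab}(b) and the bound $F'\ge3/4$, the labels are within $C_\eta(D+w)$ of each other, where $C_\eta$ depends only on $n$ and $\eta$. So \eqref{eq:sizes} gives $D\ge D_i/(2C_\eta R)$ for large $Q$. Lemma~\ref{lem:angle} now gives
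\[
|\Gamma(m+b_i)\Gamma'(m'+b_i)|\ge\frac{Q\rho_i}{4C_\eta R}-O(r).
\]
Suppose that (c) fails. Then \eqref{eq:center} and Lemma~\ref{lem:ext}, applied with the points $\Gamma(m-b_i)$ and $o$, bound the same distance by $O(\sqrt{hb_i})=O(\rho_i\sqrt{Q/\eta})$. This is impossible for large $Q$.
\end{proof}

\noindent\emph{Stage 2: gluing.}
In each team of round $i$, pick one member, with geodesic $\Gamma$ and center $m$. Choose $y^\pm$ uniformly in $\N\cap B(\Gamma(m\pm(1-\eta)s_i),\rho_i)$. For every member, with its own center $m$, take the time interval
\[
[\,m-|oy^-|,\ m+|oy^+|\,].
\]
Identify these intervals by translation. The centers agree modulo $1$, so the phase remains well defined. Map the glued interval at constant speed onto the geodesic from $y^-$ to $y^+$, which we call the \emph{shuttle}. Its ends become nodes.

The two remaining parts of each member's window are its \emph{ramps}. For each $\lambda=2^{-j}\eta s_i\ge\ell'$ with $j\ge1$, and each sign, choose a \emph{corner} uniformly in
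\[
\N\cap B\big(\Gamma_e(m\pm(s_i-\lambda)),\sqrt{h\lambda}\big).
\]
Assign to it the time of its foot on $\Gamma_e$. Map each ramp onto the broken geodesic from $y^\pm$ through its corners to $\Gamma_e(m\pm s_i)$, at constant speed on each piece. A piece has \emph{scale} $\lambda$ if its end nearer to the shuttle is the corner for $\lambda$. The piece next to the shuttle has scale $\eta s_i$.

Outside the kept windows, retain $x^0$. Call the resulting position map $x'$. Forget the subdivision into links, and declare the images of the active edges to be active. This completes the construction.

\subsection{Induction step: verifying the distance hypotheses}
By Lemmas~\ref{lem:two}(b) and \ref{lem:tube}, each ramp piece of scale $\lambda$ follows $\Gamma_e$ at scale $\lambda$. Each shuttle follows the geodesic of every member at scale $s_i$, within distance $O(\rho_i)$. By transitivity,
\begin{equation}\label{eq:follow}
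x'(t)\approx\sigma_e(t)\qquad\text{on every link }e.
\end{equation}

New edges in $U$ have length at least $\eta s_N/2\ge100\ell'$, and new nodes have degree $O(R^n)$. This gives (H2). A path of length at most $100\ell'$ cannot traverse a glued interval, so it lifts to a path in the graph before gluing. If it meets a link, then \eqref{eq:follow} and Lemma~\ref{lem:tube}(b) show that its gain is at least $-O(h)$. Otherwise it is unchanged. This gives (H3) when $A$ is large. Every new position in $U$ is within $O(w)$ of an old one, and $w(\ell')=\sqrt{A/\Lambda}\,w$. So (H4) holds when $\Lambda$ is large. It remains to check (H1) and (H5).

\begin{lemma}\label{lem:gain}
Every path in the new network has gain $O(h)$.
\end{lemma}
\begin{proof}
First consider the graph $G_0$ before gluing, with positions $x^0$. Take a path of length at most $10\ell$ that meets a link. Its positions follow a frame. If it is longer than $\ell/4$, its gain is $O(h)$ by Lemma~\ref{lem:tube}(b). If it is shorter, split it at the at most one link endpoint that it passes.

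Now take a path longer than $10\ell$. If it starts on a link, its initial position is at distance $4\ell+O(h)$ from the old position $4\ell$ later along the corresponding old path. Argue likewise at its end, and use the old (H1) in between. Thus all gains in $G_0$ are at most $C_0h$, with $C_0=O(1)$.

Let $G_i$ be obtained from $G_0$ by identifying the centers within each team of round at most $i$. We claim that a path in $G_i$ whose ends are not interior to kept windows of these rounds has gain at most $C_ih$, where $C_i=C_0+8i\epsilon\le C_0+1$.

Suppose that the path changes member at a center of round $i$ exactly $k\ge1$ times. The case $k=0$ is the induction hypothesis. Zones of kept windows of round $i$ are disjoint and contain no other identified points. So at each change the path runs through the incoming and outgoing half-zones in full, unless it starts or ends in one of them.

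A full passage has gain at most $-(C_0+1)h$, by Lemma~\ref{lem:two}(c). There are at most two other passages, and each has gain at most $4\epsilon h$, by \eqref{eq:center}. The remaining parts of the path lie in $G_{i-1}$, and each has gain at most $C_{i-1}h$. Their number exceeds the number of full passages by at most one. The claim follows by adding up.

A path of the new network whose ends lie outside the kept windows corresponds to a path of the same length in $G_N$. A general path consists of such a path and at most two parts, each inside the windows of a single team. Each of these parts splits into at most three paths, lying in a ramp or a shuttle. The gain within a shuttle is $O(h)$. Within a ramp, two points on equal or adjacent pieces are handled by the triangle inequality. Any other two points are separated by a time comparable to the larger of their scales, so Lemma~\ref{lem:tube}(b) applies.
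\end{proof}

We now fix $A$ large enough for (H1) and (H3). From here on, implicit constants may depend on $A$.

\subsection{Induction step: verifying the multiplicity hypothesis}\label{sub:count}
We first restate the old hypothesis (H5) in terms of labels.

\begin{lemma}\label{lem:count}
Fix points $z,q$, an anchor $a$, a phase $\phi$ and a radius $w\le D=O(\mu w)$. Consider the active links $e$ with $a_e=a$ and $|q_eq|\le D$ for which $z\approx\sigma_e(t)$ at some time $t\equiv\phi$ within $2\ell$ of $[t_u,t_v]$. There are $O(M\theta_w(q,D))$ of them.
\end{lemma}
\begin{proof}
The labels lie on a sphere about $a$. By Lemma~\ref{lem:pack}(b), they are covered by $O(\theta_w(q,D))$ balls of radius $w$. Fix one ball and one link $e$ with its label there, and let $e'$ be another, with time $t'$. By Lemma~\ref{lem:stab}(b), $|\sigma_{e'}(t'+u)\sigma_e(t+u)|=O(w)$. Comparing distances from $z$ by Lemma~\ref{lem:tube}(c), and then using Lemma~\ref{lem:stab}(a), we get $\sigma_{e'}(t'+u)\approx\sigma_e(t+u)$.

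There is a set of $O(1)$ values $u\equiv-\phi$ such that, for each $e'$, one of the times $t'+u$ is interior to the old link $e'$. This time marks an old active tick. By (K1), these ticks have $O(1)$ keys in total. Now apply (H5).
\end{proof}

Fix an $\ell'$-key $(p,z,k)$ and write $\theta=\theta_r(z,w)$. Suppose that a new active tick has this key. Lift a path that witnesses this to the graph before gluing, and let the tick lie at the integer time $t$ on the active link $e$.

The new positions are straight at scale $\ell'$, so they follow a geodesic by Lemma~\ref{lem:stab}(c). The points $p$ and $z$ are within $O(r)$ of that geodesic. By Lemma~\ref{lem:tube}(b), their feet are $t-kh'+O(h)$ and $t^*+O(h)$, where $t^*=t-kh'+|pz|$. Now \eqref{eq:follow} and Lemma~\ref{lem:tube}(d) give
\begin{equation}\label{eq:rel}
p\approx\sigma_e(t-kh'),\qquad z\approx\sigma_e(t^*).
\end{equation}
Call an active link \emph{relevant} if \eqref{eq:rel} holds for some integer $t$ within $\ell$ of $[t_u,t_v]$. This does not depend on the random choices. The integer $t$ is unique, and $t^*\bmod1$ is the same for all relevant links.

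Apply Lemma~\ref{lem:ext} with the points $p$ and $z$, which are at distance $\asymp\ell'$. It shows that for $u\asymp\ell$, the points $\sigma_e(t^*+u)$ of all relevant links are within $O(\ell\sqrt{h/\ell'})=O(\mu w)$ of each other. The relevant links have $O(1)$ anchors. For each anchor, their labels therefore lie within $O(\mu w)$ of one of them, say $q_0$. By \eqref{eq:mono} and Lemma~\ref{lem:pack}(a),
\begin{equation}\label{eq:liou}
\theta_w(q_0,\mu w)\le\theta_r(q_0,w)=O(\theta).
\end{equation}
So Lemma~\ref{lem:count} shows that \emph{there are $O(M\theta)$ relevant links}.

\medskip\noindent\emph{Ticks outside the glued intervals.}
Fix a relevant link $e$ and its time $t$. A \emph{nominal center} of round $i$ is a time at which $\sigma_e$ crosses one of the spheres of that round. Each actual center is within $O(w)$ of a nominal one.

Let $E_i$ be the event that the distance from $t$ to some nominal center of round $i$ lies in $[(1-2\eta)s_i,(1+2\eta)s_i]$. Let $E$ be the union of the events $E_i$ and the following two:
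\begin{itemize}
\item $t$ is within $3\eta\ell$ of $t_u+\chi_u$ or of $t_v+\chi_v$;
\item for no $i$ is there a nominal center of round $i$ within $s_i/2$ of $t$.
\end{itemize}
These events depend only on the variables $\chi$ and $\alpha$. We have $\mathbb P(E_i)=O(\eta/Q)$, and
\[
\mathbb P(E)=O\big(N\eta/Q+\eta+(1-1/(2Q))^N\big)=O(\sqrt\eta).
\]

Suppose that $t$ is a time of the slid link and that $E$ fails. Then $t$ lies in a glued interval. Indeed, $t$ is within $s_i/2+O(w)$ of the center of some window of some round $i$. If that window is kept, we are done. Otherwise $t$ is within $2b_i\le\eta s_j/2$ of a kept window of a round $j<i$. Since $E_j$ fails, $t$ lies in the glued part of that window.

So there are two ways in which $e$ can supply an unglued tick with our key. In the first, $E$ occurs and $\Gamma_e$ passes within $O(r)$ of $z$. In the second, some $E_i$ occurs, and $t$ lies on a ramp piece of round $i$ that passes within $O(r)$ of $z$. Given $\alpha_{e,i}$, the scale $\lambda$ of this piece has $O(1)$ possible values. The second way requires $\dist(z,\Gamma_e)=O(\sqrt{h\lambda})$. Given Stage 1, it then has probability $O(1/\theta_r(z,\sqrt{h\lambda}))$. This follows from Lemma~\ref{lem:hit}, and is trivial for the last piece of a ramp.

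Thus the conditional probability given Stage 1 is $O(Y_e)$, where
\[
Y_e=\mathbf 1_E\,\mathbf 1\{\dist(z,\Gamma_e)\le Cr\}+\sum_i\mathbf 1_{E_i}\sum_\lambda\frac{\mathbf 1\{\dist(z,\Gamma_e)\le C\sqrt{h\lambda}\}}{\theta_r(z,\sqrt{h\lambda})}.
\]
Here $C=O(1)$, and $\lambda$ runs over the $O(1)$ possible values. Applying Lemma~\ref{lem:hit} to $\Gamma_e$, given the variables $\chi$ and $\alpha$, we get $\E Y_e=O(\sqrt\eta/\theta)$. Summing over the relevant links gives
\begin{equation}\label{eq:Y}
\E\sum_eY_e=O(\sqrt\eta\,M).
\end{equation}

\noindent\emph{The number of teams.}
Fix a type $(i,a,\zeta,o,q,\phi)$ and a link $e_0$ that can have a window of this type. Let $Z$ be the number of windows of this type with labels within $D_i/R$ of $q_{e_0}$.

A link with such a window satisfies $o\approx\sigma_e(m)$ with $m\equiv\phi$. By Lemma~\ref{lem:count}, there are $O(M\theta_w(q_{e_0},D_i/R))$ candidates. By (H4) and Lemma~\ref{lem:porous}, this number is $O(MR^{-\kappa}\theta_w(q,D_i))$. For each candidate, three things must happen:
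\begin{itemize}
\item $\alpha_{e,i}$ selects the radius $\zeta$, which has probability $\eta/Q$;
\item $\Gamma_e$ meets $B(o,r)$, which has probability $O(1/\theta_r(o,w))$ by Lemma~\ref{lem:hit};
\item $j_e$ produces the phase $\phi$, which has conditional probability at most $2\epsilon$.
\end{itemize}
Therefore
\begin{equation}\label{eq:Z}
\E Z=O\Big(MR^{-\kappa}\,\frac{\eta\epsilon}Q\,\frac{\theta_w(q,D_i)}{\theta_r(o,w)}\Big).
\end{equation}

We apply Lemma~\ref{lem:lll} to the variables of Stage 1, grouping $(\chi_v,y_v)$ as one variable. The functions are the sums $\sum_eY_e$ for all keys, and all the counts $Z$. Each is a sum over at most $KM$ links of terms bounded by $K$. Each variable affects at most $2\Delta$ links, and each link enters at most $K\ell M$ functions. The bounds in \eqref{eq:Y} and \eqref{eq:Z} are at least $M/K$, which exceeds $M^{2/3}$.

So we may fix an outcome of Stage 1 for which \eqref{eq:Y} and \eqref{eq:Z} hold without the expectations, for all keys and all types. In particular, the right side of \eqref{eq:Z} bounds the number of teams of each type.

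\medskip\noindent\emph{Ticks in the glued intervals.}
A team of round $i$ supplies at most one tick with our key. If it supplies one, then it has a relevant member, and $z$ is within $O(\rho_i)$ of that member's geodesic at a time in the window. Also, its shuttle must pass within $O(r)$ of $z$. By Lemma~\ref{lem:hit}, this has probability $O(1/\theta_r(z,\rho_i))$.

We count the types $(i,a,\zeta,o,q,\phi)$ of teams with such a member.
\begin{itemize}
\item There are $O(1)$ choices of $a$. Since $\zeta\in\eta s_i\Z$ and $\zeta=|az|+O(s_i)$, there are $O(1/\eta)$ choices of $\zeta$.
\item The possible points $q$ are $D_i$-separated. They lie within $D_i$ of the sphere of radius $10\ell$ about $a$, and within $O(\mu w)$ of $q_0$. Apply Lemma~\ref{lem:pack}(b) to $w$-separated subsets of the balls $B(q,D_i/3)$. With \eqref{eq:liou}, this gives $\sum_q\theta_w(q,D_i)=O(\theta)$.
\item Fix $a,\zeta,q$. By Lemma~\ref{lem:two}(a) and the bound $F'\ge1/2$, the possible points $o$ lie in a ball of radius $O(\rho_i)$. They are within $r$ of the sphere of radius $\zeta$. By Lemma~\ref{lem:pack}, there are $O(\theta_r(z,\rho_i))$ of them, and each has $\theta_r(o,w)\asymp\theta$.
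\item Fix $o$ as well. By \eqref{eq:rel} and transitivity, the foot of $z$ on the member's geodesic is $t^*+O(h)$. Lemma~\ref{lem:two}(b) then determines $m\bmod1$ up to $O(h)$. This leaves $O(1/\epsilon)$ choices of $\phi$.
\end{itemize}
Multiply these counts by \eqref{eq:Z} and by the probability for the shuttle. Round $i$ contributes $O(MR^{-\kappa}/Q)$ ticks in expectation, so all $N$ rounds contribute $O(MR^{-\kappa}/\sqrt\eta)$.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Only (H5) remains. We have bounded the number of ticks with a given key by a sum of at most $KM$ indicators, whose expectation over Stage 2 is
\[
O\big((\sqrt\eta+R^{-\kappa}/\sqrt\eta)M\big).
\]
This is at most $M/8$ if $\eta$ is small and then $R$ is large. Each indicator depends on at most $K$ variables of Stage 2. Each such variable affects at most $K$ indicators in any one sum, and at most $K\ell$ sums. By Lemma~\ref{lem:lll}, some outcome makes every sum at most $M/8+M^{2/3}\le M/4$.
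\end{proof}

\subsection{The initial network}\label{sub:init}
Let $L_0$ be a large power of $2$, to be chosen later. A \emph{level} is a power $L\ge L_0$ of $2$. In this subsection, closeness at level $L$ refers to the parameters $(L,h(L))$.

A \emph{state} of level $L$ is a pair $(\gamma,s)$, where $\gamma$ is a thick geodesic and $s$ is at distance at least $50L$ from its ends. Its \emph{key set} consists of the $L$-keys of $\gamma$ at the times $s+j$, for integers $|j|\le L/10$. Choose a maximal family of states with disjoint key sets, and call its members \emph{hubs}. There are finitely many hubs in all.

By maximality and (K2), for every state $(\gamma,s)$ there are an integer $|j|\le L/5$ and a hub $(\gamma',s')$ such that
\begin{equation}\label{eq:hub}
\gamma'(s'+u)\approx\gamma(s+j+u)\qquad(|u|\le20L).
\end{equation}

\begin{lemma}\label{lem:sparse}
Given a geodesic $\sigma$, there are $O(1)$ pairs of a hub $(\gamma,s)$ of level $L$ and an integer $|j|\le3L$ such that $\gamma(s+j+u)\approx\sigma(u)$ for $|u|\le5L$.
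\end{lemma}
\begin{proof}
Let $j_0$ be a multiple of $\lfloor L/10\rfloor$ nearest to $j$. By (K1), the key of $\gamma$ at time $s+j-j_0$ has $O(1)$ possible values. It belongs to the key set of the hub, so there are $O(1)$ hubs. Each hub admits at most one $j$, because $h(L)$ is small.
\end{proof}

We define a \emph{route} for every thick geodesic $\gamma:[0,T]\to X$ with $T\ge1000L_0$. Start with $s_1^*=100L_0$. Given $s_i^*$, let $L_i$ be the level with
\[
100L_i\le\min(s_i^*,T-s_i^*)<200L_i,
\]
and stop if there is none. Use \eqref{eq:hub} to choose a hub of level $L_i$ that matches $\gamma$ at a time $s_i=s_i^*+j_i$. Then put
\[
s_{i+1}^*=s_i+L_i-A_0h(L_i),
\]
where $A_0$ is a large constant. Consecutive levels differ by a factor of at most $2$. Each level occurs $O(1)$ times, and the first and last levels equal $L_0$.

The nodes of the network include all hubs, with phase $0$. The position of the hub $(\gamma',s')$ is $\gamma'(s')$. Join consecutive hubs of each route by an edge of \emph{level} $L_i$ and integer length $L_i+j_{i+1}\in[0.6L_i,1.4L_i]$. Identify edges that have the same ends and the same length. Map each edge at constant speed onto a geodesic.

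By Lemma~\ref{lem:tube}(b), the ends of this edge are at distance $s_{i+1}-s_i+O(h(L_i))$. For large $A_0$, this is at most its length. Finally, give each hub $(\gamma',s')$ of level $L$ an incoming and an outgoing \emph{stub} of level $L$ and length $L$, mapped isometrically along $\gamma'$.

The network has the following properties.
\begin{enumerate}[(N1)]
\item Every path has gain at most $0$.
\item Each edge of a route follows the thick geodesic that produced it. By \eqref{eq:hub}, it also follows the geodesics of its two hubs. So paths of length at most $L/10$ that meet an edge of level $L$ have gain at least $-O(h(L))$.
\item All degrees are $O(1)$, by (N2) and Lemma~\ref{lem:sparse}. Adjacent edges have levels within a factor $4$.
\item On edges of level $L$, we have $W\ge c_0\sqrt L-1-O(w(L))$.
\item The route of $\gamma$ has length at most $T+O(1)$, since $\sum_Lh(L)=O(1)$. Its ends are within $O(L_0)$ of the ends of $\gamma$.
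\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:main}}
\emph{Running the induction.}
Fix $\Delta$ large enough for Proposition~\ref{prop:step} and for (N3). Choose a large constant $\Theta$, then a large integer $g_0$, and then $L_0\ge\Theta\Lambda^{g_0}$. All of these depend only on $n$.

Put $\ell_g=\Lambda^g$ and $M_g=2^g$. Start with all edges passive, and with $g\ge g_0$ so large that $\Theta\ell_g$ exceeds every level in use. Then (H1)--(H5) hold with parameters $(\ell_g,M_g)$. While $g>g_0$, apply Proposition~\ref{prop:step} and decrease $g$ by one. Then activate all edges of level at least $\Theta\ell_g$, except stubs.

We check that the hypotheses hold after activation, with $\ell=\ell_g$. Hypothesis (H1) is unaffected. An edge that newly enters $U$ has level at least $\Theta\ell/4$. It has never been modified, and neither has any point within $100\ell$ of it along a path. So (H2)--(H4) follow from (N2)--(N4), the stubs, and the choice of $\Theta$ and $g_0$.

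For (H5), let implicit constants depend on $\Lambda$ and $\Theta$. A newly active edge has level $L\asymp\ell$. By (N3), it has been modified in at most one earlier step. By \eqref{eq:follow}, it still follows its thick geodesic. By (H3) and Lemma~\ref{lem:stab}(a), so does every path of length $O(\ell)$ considered in the definition of the keys of its ticks.

If two such ticks have the same $\ell$-key, then (K2) shows that their thick geodesics follow each other, with the ticks at corresponding times. By Lemma~\ref{lem:sparse} and (N3), there are $O(1)$ newly active ticks with a given key. So the total is at most $M_{g+1}/4+O(1)\le M_g$, as required.

\medskip\noindent\emph{Passing to an undirected graph.}
At $g=g_0$, every edge other than a stub is active, and $h$ is as small as we wish. From now on, implicit constants may depend on $g_0$ and $L_0$.

Let $H_0$ be the undirected graph on the active ticks, in which two ticks are adjacent if an active path of length $1$ joins them. By (H5), every unit ball of $X$ contains the positions of $O(1)$ ticks.

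Sliding and gluing preserve the length of a route taken together with its initial and final stubs. The far ends of these stubs never move, and their lengths remain $O(1)$. So by (N5) and (H1), the ends of any thick geodesic of length $T\ge1000L_0$ are within $O(1)$ of two ticks at $H_0$-distance at most $T+O(1)$.

Conversely, we claim that
\begin{equation}\label{eq:lower}
|x(u)x(v)|\le d_{H_0}(u,v)+1.
\end{equation}
A path in $H_0$ gives a walk in the network that may reverse direction at ticks. Around each reversal, cut out the two adjacent half-steps. They both enter the tick or both leave it, so they have a common continuation or a common past of length $1$. By (H1), (H3) and Lemma~\ref{lem:ext}, their far ends are within $O(\sqrt h)\le1/2$ of each other. Thus each reversal has gain at most $-1/2$. Each remaining run has gain at most $h\le1/2$, and there is one more run than there are reversals. This proves \eqref{eq:lower}.

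Add to $H_0$ one path for each axis, with vertices at its integer times. Add also the points of a $1$-net, as isolated vertices. Join any two of all these vertices by a new path of length $10$ whenever their positions are within distance $3$. Give the interior vertices of such a path the position of one of its ends. Call the result $H_1$.

The graph $H_1$ has bounded degree, and its positions are $1$-dense. Each new path has gain at most $-7$, so \eqref{eq:lower} gives $d_{H_1}(u,v)\ge|x(u)x(v)|-O(1)$. Vertices with positions at distance $O(1)$ are at graph distance $O(1)$, through the net. Proposition~\ref{prop:reduce} now gives $d_{H_1}(u,v)\le|x(u)x(v)|+O(1)$.

\medskip\noindent\emph{Reducing the degree.}
Let the degrees of $H_1$ be at most $2^m$, where $m$ depends only on $n$. Replace each vertex by a collection of complete binary trees of depth $m$, one for each incident edge, and attach that edge to the root. Join every two trees of the collection by an edge between leaves, using each leaf at most once.

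Any two roots of a collection are then at distance exactly $2m+1$ within it. So the new graph has maximum degree at most three, and its distances are $(2m+2)d_{H_1}+O(1)$. Applying the whole construction to $X$ scaled by $1/(2m+2)$ proves the theorem for compact $X$.

\medskip\noindent\emph{Noncompact spaces.}
We use the exhaustion of Cheeger and Gromoll \cite{CG}. Fix $p\in X$, and let $f(y)$ be the supremum of $\lim_{t\to\infty}(t-|y\gamma(t)|)$ over all rays $\gamma$ from $p$. By (F1), $f$ is convex. The set $X_j=\{f\le j\}$ is closed and convex, contains $B(p,j)$, and contains no ray from $p$. It is therefore a compact Alexandrov space of nonnegative curvature and dimension at most $n$.

Approximate each $X_j$ with the same error, and root the graph at a vertex with position near $p$. The degrees are at most three and $X$ is proper. So along a subsequence, the rooted graphs converge locally and the positions of their vertices converge. The limit approximates $X$ with the same error. \qed

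\begin{thebibliography}{99}
\bibitem{AK} D. Aldous and W. Kendall. Short-length routes in low-cost networks via Poisson line patterns. \emph{Adv. in Appl. Probab.} 40 (2008), 1--21.
\bibitem{AS} N. Alon and J. Spencer. \emph{The Probabilistic Method}. Wiley, fourth edition, 2016.
\bibitem{Be13} I. Benjamini. Euclidean vs.\ graph metric. In \emph{Erd\H os Centennial}, Springer, 2013.
\bibitem{Be26} I. Benjamini. Euclidean vs graph metric: the fixed-source problem. arXiv:2606.13271.
\bibitem{BBI} D. Burago, Yu. Burago and S. Ivanov. \emph{A Course in Metric Geometry}. Amer. Math. Soc., 2001.
\bibitem{BI} D. Burago and S. Ivanov. Uniform approximation of metrics by graphs. \emph{Proc. Amer. Math. Soc.} 143 (2015), 1241--1256.
\bibitem{BGP} Yu. Burago, M. Gromov and G. Perelman. A. D. Alexandrov spaces with curvature bounded below. \emph{Russian Math. Surveys} 47 (1992), 1--58.
\bibitem{CCD} Z. Cai, K. Chen, S. Du, A. Filtser, S. Pettie and D. Skora. The squishy grid problem. arXiv:2507.23105.
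\bibitem{CG} J. Cheeger and D. Gromoll. On the structure of complete manifolds of nonnegative curvature. \emph{Ann. of Math.} 96 (1972), 413--443.
\bibitem{McD} C. McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, Cambridge Univ. Press, 1989.
\bibitem{PPS} J. Pach, R. Pollack and J. Spencer. Graph distance and Euclidean distance on the grid. In \emph{Topics in Combinatorics and Graph Theory}, Physica, 1990.
\bibitem{PT} J. Pach and G. Tardos. Cutting a convex body into fat parts and approximating Euclidean distance by graph distances. arXiv:2609.20702.
\bibitem{Per} O. Perron. \"Uber einen Satz von Besicovitsch. \emph{Math. Z.} 28 (1928), 383--386.
\bibitem{RS} C. Radin and L. Sadun. The isoperimetric problem for pinwheel tilings. \emph{Comm. Math. Phys.} 177 (1996), 255--263.
\end{thebibliography}

\end{document}
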